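\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}

\begin{document}
\title[The porous medium equation with nonlocal pressure]{Smoothness of the free boundary for the porous medium equation with nonlocal pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}
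\keywords{nonlocal, porous medium equation, free boundary, large solution}
\subjclass[2020]{35R35, 35R11, 35K65, 35B65}

\begin{abstract}
We study the free boundary in the Caffarelli--V\'azquez equation $\partial_tu=\dvg(u\nabla(-\Delta)^{s-1}u)$, for all $n\ge2$ and $s\in(0,1)$. Suppose that the initial datum vanishes like $\dist^s$ and has a fixed finite amount of regularity. We prove that, on a short time interval, the weak solution is unique, and that both the free boundary and $u^{1/s}$ become $C^\infty$ instantly. Near the Barenblatt profile this holds for all times, and the rescaled free boundary converges smoothly to a sphere. The proof rests on boundary estimates for the linearized equation, whose solutions blow up like $\dist^{s-1}$.
\end{abstract}
\maketitle

\section{Introduction}

The equation
\begin{equation}\label{eq:PME}
\partial_tu=\dvg(u\nabla p),\qquad p=(-\Delta)^{s-1}u\qquad\text{in }(0,T)\times\R^n,
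\end{equation}
with $s\in(0,1)$, was introduced by Caffarelli and V\'azquez \cite{CaVa11a}. It models a gas in a porous medium whose pressure depends nonlocally on the density $u\ge0$. It is also the mean field equation for particles with Riesz repulsion \cite{Due16,Ser20}, and for $n=1$ it describes dislocations \cite{BKM10}. Our $1-s$ is the parameter called $s$ in \cite{CaVa11a}.

The theory of \emph{weak solutions} is well developed. They exist and propagate with finite speed \cite{CaVa11a}, and they are H\"older continuous with some small exponent \cite{CSV13,CaVa16}. For large times they approach a Barenblatt solution \cite{CaVa11b}, which is explicit \cite{BIK15}:
\begin{equation}\label{eq:Bar}
\begin{gathered}
u(t,x)=R(t)^{-n}U_*(x/R(t)),\\
U_*(x)=c_*(1-|x|^2)_+^s,\qquad R(t)=(1+(n+2s)t)^{\frac1{n+2s}}.
\end{gathered}
\end{equation}
Here $c_*$ is such that $(-\Delta)^sU_*=n$ in $B_1$.

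Finite propagation creates a \emph{free boundary} $\partial\{u>0\}$, about which far less is known. For the classical porous medium equation, Daskalopoulos and Hamilton \cite{DaHa98} and Koch \cite{Koc99} proved that nondegenerate data produce a $C^\infty$ free boundary for a short time. For \eqref{eq:PME}, the regularity of the free boundary, the optimal regularity of $u$, and uniqueness for $n\ge2$ have been open since the model was proposed; see the surveys \cite{Vaz12,Vaz14}. The equation has no comparison principle \cite{CaVa11a}.

The closest results that we know are the following. Local well-posedness holds in Sobolev spaces of high order on $\R^n$ \cite{ChJe21}, and weak-strong uniqueness holds when $D^2p\in L^\infty(\R^n)$ \cite{Due16}. Both settings exclude \eqref{eq:Bar}, for which $u$ is only $C^s$ and $D^2p$ blows up outside the support. In dimension one there are uniqueness results \cite{BKM10} and rates of convergence in integral norms \cite{CHSV15}.

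\subsection{Main results}

We call $w\in C^m(\R^n)$ a \emph{defining function} if $w$ is a negative constant outside a ball, $\nabla w\ne0$ on $\{w=0\}$, and $\{w>0\}$ is nonempty and connected. A \emph{weak solution} on $[0,T]$ is a bounded function $0\le u\in C([0,T];L^1(\R^n))$ with $\nabla p\in L^2((0,T)\times\R^n)$ that satisfies \eqref{eq:PME} in distributions. The solutions of \cite{CaVa11a} lie in $L^2(0,T;H^s(\R^n))$, so for $n\ge2$ they belong to this class.

Our main theorem is the nonlocal counterpart of the short time result of \cite{DaHa98,Koc99}.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $s\in(0,1)$. There is $m_0=m_0(n,s)\in\N$ with the following property. Let $u_0=(w_0)_+^s$, where $w_0$ is a $C^{m_0}$ defining function.

Then, for some $T>0$, equation \eqref{eq:PME} has exactly one weak solution on $[0,T]$ with $u(0)=u_0$. Its free boundary
\[
\Gamma=\partial\{u>0\}\cap\{0<t<T\}
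\]
is a $C^\infty$ hypersurface. Moreover, for $0<t<T$ the function $u^{1/s}$ is $C^\infty$ in $\{u>0\}$ up to $\Gamma$, and its spatial gradient does not vanish on $\Gamma$.
\end{theorem}

In particular, the optimal regularity of these solutions is $C^s$. No smallness, symmetry or convexity is assumed. One should not expect the conclusion for all times, since distant parts of the support may collide. Near the Barenblatt solution it does persist.

\begin{theorem}\label{thm:global}
Let $n,s,m_0$ be as above, and fix a smooth defining function $d_*$ with $U_*=(d_*)_+^s$. There are $\eps,c>0$ such that, if
\[
\|w_0-d_*\|_{C^{m_0}(\R^n)}\le\eps\qquad\text{and}\qquad\int u_0=\int U_*,
\]
then Theorem \ref{thm:main} holds for every $T>0$. Moreover, $U=R(t)^nu(t,R(t)\,\cdot)$ satisfies
\[
\|U^{1/s}-d_*\|_{C^k(\overline{\{U>0\}})}\le C_kR(t)^{-c}\qquad\text{for all }k\in\N,\ t\ge1.
\]
\end{theorem}

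The condition on the mass is a normalization, since $\lambda u(\lambda t,x)$ also solves \eqref{eq:PME}. As far as we know, these are the first results on the smoothness of the free boundary of \eqref{eq:PME} for nondegenerate data in several dimensions. We have not optimized $m_0$, and we make no claim about arbitrary bounded data or about the solution after a singularity.

\subsection{Large solutions and the linearized problem}

If the boundary of a function $u\asymp d^s$ is displaced, the variation of $u$ has the form $\psi=d^{s-1}\eta$. It is a ``large'' function in the sense of \cite{Gru14,Aba15}. Ros-Oton and Weidner \cite{RoWe24} treat the quotient $\eta$ as the unknown and prove localized estimates for it up to the boundary, with a view to linearized free boundary problems. For the stationary one-phase problem this approach was continued in \cite{BRW25}. We take this idea from \cite{RoWe24} and apply it to \eqref{eq:PME}.

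In a half-space, the principal part of the linearized equation is
\begin{equation}\label{eq:model}
\partial_t\eta=x_n\Delta\phi+s\,\partial_n\phi,\qquad\phi=(-\Delta)^{s-1}\big((x_n)_+^{s-1}\eta\big).
\end{equation}
On $\{x_n=0\}$ it becomes $\partial_t\eta=s\,\partial_n\phi$. This dynamic condition replaces the Neumann condition of \cite{RoWe24}, so the estimates of that paper do not apply directly. We use instead the identity
\[
(-\Delta)^s\big((x_n)_+^s\eta\big)=-x_n\Delta\phi-2s\,\partial_n\phi\qquad\text{in }\{x_n>0\}.
\]
It reduces the regularity of $\eta$ to a degenerate local equation for $\phi$, followed by an ordinary nonlocal Dirichlet problem. The outcome is a gain of $s$ derivatives up to the boundary (Proposition \ref{prop:ell}).

\subsection{Strategy of the proof}

Since $s<1$, transport along the free boundary is of higher order than the diffusion in \eqref{eq:model}. We therefore work in Lagrangian coordinates. The proof has four steps.

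\emph{First}, we solve the linearized problem. Energy estimates control time derivatives, and the estimate for $\eta$ converts them into space derivatives. Such an exchange is familiar from the physical vacuum problem \cite{CoSh12}. We localize at scale $1/\La$, and find that coefficients oscillating at frequency $\La$ cost only a fixed power of $\La$.

\emph{Second}, we construct smooth solutions by a Nash--Moser iteration \cite{Mos61}, with the good unknown of Alinhac \cite{Ali89}. See \cite{Lin05} for a similar use of the method for fluids.

\emph{Third}, we prove instantaneous smoothing. We linearize at a smoothed copy of the solution. The error is quadratic, which almost doubles the regularity, in the spirit of \cite{Bon81}. The Lagrangian map itself does not improve, so the particles must be relabeled at each stage.

\emph{Fourth}, we prove uniqueness with the modulated energy of \cite{Due16,Ser20}. To compensate for the blow-up of $D^2p$, we add a moving version of the effective confining potential used for Riesz gases \cite{PeSe17}.

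\subsection{Organization of the paper}

Section \ref{sec:prelim} contains notation, known results and the Lagrangian formulation. The linearized operator is studied in Section \ref{sec:ell} and its evolution in Section \ref{sec:lin}. Sections \ref{sec:NM}, \ref{sec:smooth} and \ref{sec:uniq} treat existence, smoothing and uniqueness. The two theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and function spaces}

We write $I=(-\Delta)^{s-1}$. It is the convolution with $g(z)=c|z|^{2-2s-n}$, where $c>0$. If $K(z)=c_{n,s}|z|^{-n-2s}$ is the kernel of $(-\Delta)^s$, then
\begin{equation}\label{eq:g}
\Delta g=K,\qquad\nabla g=-\tfrac1{2s}zK\qquad\text{for }z\ne0.
\end{equation}
Fix a smooth defining function $d$, and set $\Omega=\{d>0\}$ and $\rho=d_+^s$. A \emph{large function} is $\psi=d^{s-1}\eta$ with $\eta\in C^\infty(\Ob)$, extended by zero. The letters $\psi$ and $\eta$ are always related in this way. We write $\eta\in C^\infty_\circ$ if $\int\psi=0$. Since $\int_{\Omega\cap B_\varrho(x)}d^{s-1}\le C\varrho^{n+s-1}$, we have
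\begin{equation}\label{eq:int}
\int_{\Omega\cap B_\varrho(x)}g(x-y)d^{s-1}(y)\,dy\le C\varrho^{1-s}\qquad(x\in\R^n,\ \varrho>0).
\end{equation}

Let $\|\psi\|_H^2=\langle\psi,I\psi\rangle$, and let $H$ be the space of distributions supported in $\Ob$ for which this norm is finite. Large functions are dense in $H$. The dual of $H$ is $H^*=H^{1-s}(\Omega)$, with norm $\|\cdot\|_*$. On $\R^n$, the norm $\|\cdot\|_H$ is dual to the Gagliardo seminorm of order $1-s$. Changing variables in the latter, we obtain for push-forwards
\begin{equation}\label{eq:push}
e^{-CL}\|\psi\|_H\le\|(\id+Y)_\#\psi\|_H\le e^{CL}\|\psi\|_H\qquad\text{if }L=\operatorname{Lip}Y\le\tfrac12.
\end{equation}
Let $\|\cdot\|_\rho$ be the norm of $L^2(\rho\,dx)$, and let $V$ be the completion of $C^\infty(\Ob)$ under $\|\phi\|_V=\|\phi\|_*+\|\nabla\phi\|_\rho$.

\begin{lemma}\label{lem:poinc}
We have $\inf_{c\in\R}\|\phi-c\|_*\le C\|\nabla\phi\|_\rho$ for all $\phi\in V$.
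\end{lemma}

\begin{proof}
The flow $\Phi_\theta$ of $\nabla d$ satisfies $d\circ\Phi_\theta\ge c\theta$ in $\Omega$ for $0<\theta\le1$. By Cauchy--Schwarz along the flow lines,
\[
\|\phi\circ\Phi_\theta-\phi\|_{L^2(\Omega)}+\theta\|\nabla(\phi\circ\Phi_\theta)\|_{L^2(\Omega)}\le C\theta^{1-s/2}\|\nabla\phi\|_\rho.
\]
Thus, modulo constants, $\|\nabla\phi\|_\rho$ controls the norm of $\phi$ in $(L^2,H^1)_{1-s/2,\infty}\subset H^{1-s}(\Omega)$.
\end{proof}

For $\La\ge1$ we use the following norms, for functions of $x$ and of $(t,x)$ respectively:
\[
|f|_\beta=\|f\|_\infty+\La^{-\beta}\|f\|_{C^\beta},\qquad
\|f\|_{m,\La}=\max_{j+|\alpha|\le m}\La^{-sj-|\alpha|}\|\partial_t^j\partial_x^\alpha f\|_\infty.
\]
We write $f=O_\La(\eps)$ if $\|f\|_{m,\La}\le C_m\eps$ for every $m$. After the dilation $(t,x)\mapsto(\La^st,\La x)$ these are equivalent to the usual norms. Hence product, composition and interpolation inequalities hold uniformly in $\La$. In particular, for every $\theta\in(0,1)$,
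\begin{equation}\label{eq:interp}
f=O_\La(L),\quad\|f\|_\infty\le\eps\le L\qquad\Longrightarrow\qquad f=O_\La(L^\theta\eps^{1-\theta}).
\end{equation}
A function on $[0,T]\times\Ob$ is \emph{flat} if its extension by zero to $t<0$ is smooth. For flat functions the constants in \eqref{eq:interp} do not depend on $T$. For a function of $(t,x)$, the norm $\|f\|_{C^k}$ includes time derivatives, while $\|f(t)\|_{C^k}$ does not.

\subsection{Three known regularity results}

The first result is the case $\mu=s-1$ of the H\"ormander--Grubb theory of $\mu$-transmission operators \cite[Proposition 2.6 and Theorem 4.4]{Gru15}. It applies because the symbols below are even and homogeneous of degree $2\mu$, and $|\xi|^{2\mu}$ has factorization index $\mu$.

\begin{theorem}\label{thm:grubb}
\begin{enumerate}
\item[(i)] Let $k\in C^\infty(\R^n\setminus\{0\})$ be even and homogeneous of degree $2-2s-n$. If $\psi$ is a large function, then $k*\psi\in C^\infty(\Ob)$.
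\item[(ii)] If $\psi\in H$ and $I\psi\in C^\infty(\Ob)$, then $\psi$ is a large function.
\end{enumerate}
\end{theorem}

We call $\beta>1$ \emph{nonresonant} if $\beta+js\notin\N$ for all integers $j\ge0$. The next statement combines \cite[Theorem 1.4 and Proposition 4.1]{AbRo20} with the interior Schauder estimate.

\begin{theorem}\label{thm:AR}
Let $\beta$ be nonresonant. Let $w$ be smooth in $B_1$, with $|w|+|\nabla w|\ge1/L$ and $\|\nabla w\|_{C^{\beta+2}(B_1)}\le L$, and set $D=B_1\cap\{w>0\}$. If $v$ is bounded, $(-\Delta)^sv=F$ in $D$, and $v=0$ in $B_1\setminus D$, then
\[
\|v/w^s\|_{C^{\beta+s}(D\cap B_{1/2})}\le C(n,s,\beta,L)\big(\|F\|_{C^\beta(D)}+\|v\|_{L^\infty(\R^n)}\big).
\]
\end{theorem}

The third result is \cite[Theorem 1.1]{TTV24}.

\begin{theorem}\label{thm:TTV}
Let $0<\beta\notin\N$, and let $a\in C^\beta(B_1^+)$ be symmetric and uniformly elliptic. Suppose that $\phi\in H^1(B_1^+,x_n^s\,dx)$ satisfies $\int_{B_1^+}x_n^s(a\nabla\phi+F)\cdot\nabla\varphi=0$ for all $\varphi\in C_c^\infty(B_1)$. Then
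\[
\|\phi\|_{C^{\beta+1}(B_{1/2}^+)}\le C\big(\|F\|_{C^\beta(B_1^+)}+\|\phi\|_{L^2(B_1^+,x_n^s\,dx)}\big),
\]
where $C$ depends on $n,s,\beta$, the ellipticity, and $\|a\|_{C^\beta}$.
\end{theorem}

This covers right-hand sides $x_n^{s-1}h$ with $h\in C^\beta$, because
\[
x_n^{s-1}h=\partial_n\Big(x_n^s\int_0^1\theta^{s-1}h(x',\theta x_n)\,d\theta\Big).
\]
We use it in boundary charts with $x_n=d$. Combined with Lax--Milgram and Lemma \ref{lem:poinc}, it shows that for smooth $a$ and $h\in C^\infty_\circ$ there is $\phi\in C^\infty(\Ob)$ with
\begin{equation}\label{eq:neumann}
-\dvg(\rho a\nabla\phi)=d^{s-1}h,\qquad\|\nabla\phi\|_{C^\beta}\le C\|h\|_{C^\beta}\quad(0<\beta\notin\N).
\end{equation}

\subsection{Potentials of large functions}

An \emph{amplitude} is a smooth function $b(x,y,z)$ on $\Ob\times\Ob\times(\R^n\setminus\{0\})$ that is even and homogeneous of degree $2-2s-n$ in $z$. We set
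\[
[b]_{\beta,N}=\sup_{|z|=1,\ |\gamma|\le N}\|\partial_z^\gamma b(\cdot,\cdot,z)\|_{C^\beta},\qquad
\mathcal Kb(x)=\int_\Omega b(x,y,x-y)d^{s-1}(y)\,dy.
\]

\begin{lemma}\label{lem:pot}
For every $\beta\ge0$ there are $C$ and $N$ such that $\|\mathcal Kb\|_{C^\beta(\Ob)}\le C[b]_{\beta,N}$. Moreover, for large functions $\psi,\psi'$,
\[
\Big|\iint b(x,y,x-y)\psi(x)\psi'(y)\,dx\,dy\Big|\le C[b]_{2n+3,N}\|\psi\|_H\|\psi'\|_H.
\]
\end{lemma}

\begin{proof}
Let $k$ be as in Theorem \ref{thm:grubb}. We first show, for integers $m\ge0$, that
\begin{equation}\label{eq:conv}
\|k*\psi\|_{C^m(\Ob)}\le C\|k\|_{C^N(\mathbb S^{n-1})}\|\eta\|_{C^m(\Ob)}.
\end{equation}
For $m=0$ this is \eqref{eq:int}. If $\eta$ is a polynomial of degree less than $m$, it follows from Theorem \ref{thm:grubb}(i) and the closed graph theorem in the variable $k$.

In general, normalize both norms on the right to be one. Fix $x\in\Omega$ and let $\varrho=\dist(x,\partial\Omega)$. After subtracting a Taylor polynomial, we may assume $|D^j\eta(y)|\le C|x-y|^{m-j}$ for $j\le m$. Let $\chi$ be a standard cutoff between $B_{\varrho/4}(x)$ and $B_{\varrho/2}(x)$. Then $|D^m(\chi\psi)|\le C\varrho^{s-1}$. We let the derivatives fall on $\chi\psi$ in $k*(\chi\psi)$, and on $k$ in $k*((1-\chi)\psi)$. This gives
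\[
|D^m(k*\psi)(x)|\le C\varrho^{s-1}\varrho^{2-2s}+C\int_\Omega g(x-y)d^{s-1}(y)\,dy\le C,
\]
and proves \eqref{eq:conv}.

Next let $b=b_0(x,y)k(z)$. Apply \eqref{eq:conv} to $\eta=\partial_{x'}^\alpha b_0(x',\cdot)$ and restrict to $x'=x$. We get $\|\mathcal Kb\|_{C^m}\le C\|k\|_{C^N}\|b_0\|_{C^m}$, and real interpolation gives the same for noninteger orders.

For the second estimate, extend $b_0$ periodically and expand it in a Fourier series. Multiplication by $e^{i\ell\cdot x}$ has norm at most $C(1+|\ell|)$ on $H$, and $|\hat k(\xi)|\le C\|k\|_{C^N}|\xi|^{2s-2}$. The resulting series is bounded by $C\|k\|_{C^N}\|b_0\|_{C^{2n+3}}$.

Finally, expand a general $b$ in even spherical harmonics of $z$. Their $C^N$ norms grow polynomially, so both series converge once $N$ is increased.
\end{proof}

\subsection{Smoothing operators and interpolation}

Fix a Schwartz function $\varphi$ supported in $[1,\infty)$, with integral one and all higher moments zero (see \cite{Ste70,Ryc99}). Choose cutoffs with $\sum\chi_i^2=1$ on $\Ob$, such that $\Omega$ agrees near $\operatorname{supp}\chi_i$ with a Lipschitz epigraph $\Omega_i$. Let $L_i$ be an invertible matrix whose columns are close to the vertical direction of $\Omega_i$. For $\mu\ge1$ set
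\[
S_\mu\eta(x)=\sum_i\chi_i(x)\int\varphi(y_1)\cdots\varphi(y_n)\,(\chi_i\eta)(x+\mu^{-1}L_iy)\,dy.
\]
For $0\le\beta\le\beta'$ we have
\begin{equation}\label{eq:S}
\begin{gathered}
\|S_\mu\eta\|_{C^{\beta'}}\le C\mu^{\beta'-\beta}\|\eta\|_{C^\beta},\qquad
\|\eta-S_\mu\eta\|_{C^\beta}\le C\mu^{\beta-\beta'}\|\eta\|_{C^{\beta'}},\\
\|S_\mu\eta\|_{C^\beta}\le C\mu^{\beta+n+1}\|\psi\|_H.
\end{gathered}
\end{equation}
The first two are the usual mollifier estimates. For the third, note that $\partial^\alpha S_\mu\eta(x)$ is the pairing of $\psi$ with a function supported in $\{d\ge c/\mu\}$, of $C^1$ norm at most $C\mu^{|\alpha|+n+1}$.

For functions on $(-\infty,T]\times\Ob$ we put
\[
\cS_\mu f(t)=\int\varphi(\theta)\,S_\mu f(t-\mu^{-s}\theta)\,d\theta.
\]
This operator preserves flatness. For $\mu\ge\La$,
\begin{equation}\label{eq:St}
\cS_\mu f=O_\mu(\|f\|_\infty),\qquad\|f-\cS_\mu f\|_{k,\La}\le C(\La/\mu)^{sm}\|f\|_{k+m,\La}.
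\end{equation}

\begin{lemma}\label{lem:mixed}
Let $0\le\beta<\beta'$ and $j\ge1$. For every sufficiently large integer $N$,
\begin{equation}\label{eq:mix1}
|\eta|_\beta\le C|\eta|_{\beta'}^{1-1/N}\big(\La^{n+1}\|\psi\|_H\big)^{1/N}.
\end{equation}
If $\psi\in C^N((-\infty,T];H)$, then also
\begin{equation}\label{eq:mix2}
\La^{-sj}\sup_t|\partial_t^j\eta|_\beta\le C\Big(\sup_t|\eta|_{\beta'}\Big)^{1-j/N}\Big(\La^{n+1-sN}\sup_t\|\partial_t^N\psi\|_H\Big)^{j/N}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=\sum_{\ell\ge0}\eta_\ell$, with $\eta_0=S_\La\eta$ and $\eta_\ell=(S_{2^\ell\La}-S_{2^{\ell-1}\La})\eta$. By \eqref{eq:S},
\[
|\eta_\ell|_\beta\le C2^{-\ell(\beta'-\beta)}|\eta|_{\beta'},\qquad
|\partial_t^i\eta_\ell|_\beta\le C2^{\ell(\beta+n+1)}\La^{n+1}\|\partial_t^i\psi\|_H.
\]
For \eqref{eq:mix1}, take a weighted geometric mean of these bounds with $i=0$. For \eqref{eq:mix2}, apply the Landau--Kolmogorov inequality on the half-line to each $\eta_\ell$, with $i=N$. In both cases the sum over $\ell$ converges when $N$ is large.
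\end{proof}

\subsection{The Lagrangian formulation}

In the variables $U=R^nu(t,R\,\cdot)$ and $\log R(t)$, equation \eqref{eq:PME} acquires a confining drift. To cover both forms, we fix $\kappa\in\{0,1\}$ and study
\begin{equation}\label{eq:kappa}
\partial_tu=\dvg\big(u\nabla(Iu+\tfrac\kappa2|x|^2)\big).
\end{equation}

A map $X:\Ob\to\R^n$ is \emph{admissible} if $\|X-\id\|_{C^1}\le\delta_0$. We extend $X-\id$ to $\R^n$ by Stein's operator \cite{Ste70} and a cutoff, and we choose $\delta_0$ so that $|DX-\mathrm{Id}|\le1/4$ everywhere. Put
\[
J=\det DX,\qquad a=DX^{-1}DX^{-T},\qquad\nabla_X=DX^{-T}\nabla,
\]
\[
G\psi(x)=\int g(X(x)-X(y))\psi(y)\,dy,\qquad P=G\rho+\tfrac\kappa2|X|^2.
\]
Then $X_\#\rho=(w_X)_+^s$, where $w_X=(dJ^{-1/s})\circ X^{-1}$ is a defining function. Also $G\psi=(IX_\#\psi)\circ X$. Therefore $u=X_\#\rho$ solves \eqref{eq:kappa} whenever
\[
\cF(X):=\partial_tX+\nabla_XP=0.
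\]
By \eqref{eq:push}, $G:H\to H^*$ is symmetric, bounded and coercive, uniformly over admissible maps.

We have $X(x)-X(y)=M(x,y)(x-y)$, with $M=\int_0^1DX(y+\theta(x-y))\,d\theta$. Hence
\begin{equation}\label{eq:amp}
G\psi=\mathcal Kb,\qquad b(x,y,z)=g(M(x,y)z)\,\eta(y).
\end{equation}
This includes $G\rho$, with $\eta=d$. Differentiating $b$ in $z$ costs no derivatives of $X$.

\begin{lemma}\label{lem:F}
Let $X$ and $X+\xi$ be smooth, admissible for each $t$, and bounded in $C^{k+2}$. Then $\|\cF(X)\|_{C^k}\le C$, and
\[
\|\cF'(X)\xi\|_{C^k}\le C\|\xi\|_{C^{k+2}},\qquad
\|\cF(X+\xi)-\cF(X)-\cF'(X)\xi\|_{C^k}\le C\|\xi\|_{C^{k+2}}^2.
\]
If $\xi=DX\zeta$ and $\psi=-\dvg(\rho\zeta)$, then $\psi$ is a large function and
\begin{equation}\label{eq:good}
\cF'(X)\xi=DX\big(\partial_t\zeta+a\nabla G\psi\big)+(\zeta\cdot\nabla)\cF(X).
\end{equation}
\end{lemma}

\begin{proof}
The estimates follow by differentiating the amplitude in \eqref{eq:amp} and applying Lemma \ref{lem:pot}.

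The variation of $g(X(x)-X(y))$ equals $(\zeta(x)\cdot\nabla_x+\zeta(y)\cdot\nabla_y)g(X(x)-X(y))$. We integrate by parts in $y$. This is justified by mollifying $g$, since $\rho\zeta\in W^{1,1}(\R^n)$. We obtain $\delta P=\zeta\cdot\nabla P+G\psi$. By the chain rule,
\[
\delta(\nabla_XP)=\nabla_X(\delta P-\zeta\cdot\nabla P)+(\zeta\cdot\nabla)\nabla_XP,\qquad
\partial_t\xi=DX\partial_t\zeta+(\zeta\cdot\nabla)\partial_tX.
\]
Adding these identities gives \eqref{eq:good}.
\end{proof}

\begin{definition}\label{def:reg}
Let $k_0=2n+5$. A smooth map $X(t,x)$, admissible for each $t$, is \emph{$\La$-regular} if all its derivatives in $(t,x)$ of order at most $k_0$ are $O_\La(1)$.
\end{definition}

In an estimate for a $\La$-regular map, $C$ may depend on $n,s,d$, on the order of the estimate, and on finitely many of the constants in Definition \ref{def:reg}. How many depends only on $n,s$ and that order. The letter $r$ denotes exponents that may increase from line to line, but \emph{depend only on $n$ and $s$}.

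If $X$ is $\La$-regular, then \eqref{eq:amp} and Lemma \ref{lem:pot} give
\begin{equation}\label{eq:Greg}
\begin{gathered}
\|G\psi\|_{m,\La}\le C\|\eta\|_{m,\La},\qquad\cF(X)=O_\La(\La),\\
\|\partial_t^jG\|_{H\to H^*}+\|\partial_t^j(G^{-1})\|_{H^*\to H}\le C\La^{s(j-1)}\qquad(j\ge1).
\end{gathered}
\end{equation}

We pass between densities and maps with a weighted version of Moser's lemma \cite{Mos65}.

\begin{lemma}\label{lem:moser}
There is $\delta_1>0$ such that the following holds.
\begin{enumerate}
\item[(i)] Let $w$ be a smooth defining function with $\|w-d\|_{C^4}\le\delta_1$ and $\int w_+^s=\int\rho$. Then there is a smooth admissible $X_w$ with $(X_w)_\#\rho=w_+^s$ and
\[
\|X_w-\id\|_{C^k}\le C\|w-d\|_{C^{k+3}}\qquad(k\ge1).
\]
Here $C$ depends on $k$, $d$, and an upper bound for $\|w\|_{C^{k+3}}$.
\item[(ii)] Let $X$ be smooth, $\|X-\id\|_{C^5}\le\delta_1$, and $u=X_\#\rho$. Then $u=w_+^s$ for a defining function $w$ with $\|w-d\|_{C^k}\le C_k\|u^{1/s}-d\|_{C^k(X(\Ob))}$ for all $k$. In particular, $\|w-d\|_{C^4}\le C\|X-\id\|_{C^5}$.
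\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $w_\theta=d+\theta(w-d)$. Let $\chi$ be a cutoff equal to one near $\partial\Omega$ and supported where $\nabla d\ne0$. The time-one flow $\Phi$ of $-\chi(w-d)\nabla w_\theta/|\nabla w_\theta|^2$ satisfies $w\circ\Phi=d$ near $\partial\Omega$. Thus $w_+^s=\Phi_\#(b\rho)$, where $b=(w\circ\Phi/d)^s\det D\Phi$ and $\|b-1\|_{C^{k+1}}\le C\|w-d\|_{C^{k+3}}$.

Solve $-\dvg(\rho\nabla\phi)=(b-1)\rho$ by \eqref{eq:neumann}. Dividing by $d^{s-1}$, we see that $\nabla d\cdot\nabla\phi=0$ on $\partial\Omega$. So the time-one flow $\Psi$ of $\nabla\phi/(1+\theta(b-1))$ preserves $\Ob$, and $\Psi_\#\rho=b\rho$ by the continuity equation. Take $X_w=\Phi\circ\Psi$.

(ii) Let $w-d$ be a Stein extension of $u^{1/s}-d=w_X-d$ from $X(\Omega)$. Since $w$ is $C^1$-close to $d$, its zero set is a normal graph over $\partial\Omega$. It contains the graph $X(\partial\Omega)$, so the two coincide.
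\end{proof}

\begin{remark}\label{rem:unif}
The numbers $\delta_0,\delta_1$, and the constants above for $k\le5$, use only $\|d\|_{C^{10}}$, the nondegeneracy of $d$, Lemma \ref{lem:poinc}, and Theorem \ref{thm:TTV} with $\beta<6$. They are therefore uniform for smooth $d$ in a small $C^{10}$ neighborhood of any given $C^{10}$ defining function.
\end{remark}

\section{Boundary regularity for the linearized operator}\label{sec:ell}

In this section $X$ does not depend on $t$. Applying $-\dvg(\rho\,\cdot)$ to the bracket in \eqref{eq:good} leads to the operator
\[
\cL\eta=-d^{1-s}\dvg\big(\rho a\nabla G(d^{s-1}\eta)\big),\qquad\cL:C^\infty(\Ob)\to C^\infty_\circ.
\]

\begin{proposition}\label{prop:ell}
Let $X$ be $\La$-regular and let $\beta$ be nonresonant. Then, for all $\eta\in C^\infty(\Ob)$,
\[
|\eta|_{\beta+s}\le C\La^{-s}|\cL\eta|_\beta+C\La^r\|\psi\|_H.
\]
\end{proposition}

\begin{proof}
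Let $h=\cL\eta$ and $\phi=G\psi$. By \eqref{eq:int}, $\|\phi\|_\infty\le C\|\eta\|_\infty$.

\emph{Step 1: the potential.} Let $\hat d=\La d(\cdot/\La)$, and let $\hat\phi,\hat a,\hat h$ be the compositions of $\phi,a,h$ with $x\mapsto x/\La$. Then
\[
-\dvg(\hat d^s\hat a\nabla\hat\phi)=\La^{-1}\hat d^{s-1}\hat h\qquad\text{in }\La\Omega.
\]
All derivatives of $\hat a$ and $\nabla\hat d$ are bounded uniformly in $\La$. On balls of fixed radius we apply Theorem \ref{thm:TTV} near the boundary, and the classical Schauder estimate where $\hat d\ge c$. This gives $|\phi|_{\beta+1}\le C(\La^{-1}|h|_\beta+\|\phi\|_\infty)$. Hence
\begin{equation}\label{eq:gradphi}
|\nabla\phi|_\beta\le C\big(|h|_\beta+\La\|\eta\|_\infty\big).
\end{equation}

\emph{Step 2: a Dirichlet problem.} Let $w=w_X$. On $X(\Omega)$, define $\tilde\eta$ and $\tilde h$ by $\tilde\eta\circ X=J^{-1/s}\eta$ and $\tilde h\circ X=J^{-1/s}h$. These substitutions change the norms $|\cdot|_\beta$ and $|\cdot|_{\beta+s}$ by bounded factors. We have
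\[
\tilde\psi:=X_\#\psi=w^{s-1}\tilde\eta,\qquad\tilde\phi:=I\tilde\psi=\phi\circ X^{-1},\qquad
-w\Delta\tilde\phi-s\nabla w\cdot\nabla\tilde\phi=\tilde h.
\]
For $x\in X(\Omega)$,
\[
(-\Delta)^s(w\tilde\psi)(x)=w(x)(-\Delta)^s\tilde\psi(x)+\mathrm{p.v.}\!\int K(x-y)\big(w(x)-w(y)\big)\tilde\psi(y)\,dy.
\]
Here $(-\Delta)^s\tilde\psi=-\Delta\tilde\phi$. Moreover, $\mathrm{p.v.}\!\int K(x-y)(x-y)\tilde\psi(y)\,dy=-2s\nabla\tilde\phi(x)$ by \eqref{eq:g}. Thus the bounded function $v=w_+^s\tilde\eta$ solves
\begin{equation}\label{eq:dir}
(-\Delta)^sv=F:=\tilde h-s\nabla w\cdot\nabla\tilde\phi-\mathcal R\quad\text{in }X(\Omega),\qquad v=0\quad\text{outside},
\end{equation}
where
\[
\mathcal R(x)=\int K(x-y)\big(w(y)-w(x)-\nabla w(x)\cdot(y-x)\big)\tilde\psi(y)\,dy.
\]

Let $W=dJ^{-1/s}$. Taylor's formula gives
\[
W(y)-W(x)-\nabla_XW(x)\cdot(X(y)-X(x))=Q(x,y)(x-y)\cdot(x-y).
\]
The matrix $Q$ involves three derivatives of $X$, so $Q=O_\La(1)$. Therefore $\mathcal R\circ X=\mathcal Kb$ for the amplitude $b=K(Mz)(Qz\cdot z)\eta(y)$. Lemma \ref{lem:pot}, with exponents $0$ and $\beta$, yields $|\mathcal R|_\beta\le C|\eta|_\beta$. Together with \eqref{eq:gradphi}, this gives
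\[
|F|_\beta\le C\big(|h|_\beta+|\eta|_\beta+\La\|\eta\|_\infty\big).
\]

\emph{Step 3: the quotient.} Apply Theorem \ref{thm:AR} on unit balls to $\La^sv(\cdot/\La)$, with the function $\La w(\cdot/\La)$ in place of $w$. By \eqref{eq:dir},
\[
|\eta|_{\beta+s}\le C\big(\La^{-s}|F|_\beta+\La^s\|\eta\|_\infty\big)
\le C\big(\La^{-s}|h|_\beta+|\eta|_\beta+\La\|\eta\|_\infty\big).
\]
We absorb $|\eta|_\beta$ by interpolation. Finally, \eqref{eq:mix1} with exponents $0$ and $1$ and Young's inequality give $\La\|\eta\|_\infty\le\eps|\eta|_1+C_\eps\La^r\|\psi\|_H$, with $r$ independent of $\beta$. This completes the proof.
\end{proof}

\begin{lemma}\label{lem:res}
Let $X$ be smooth and admissible, and let $\tau>0$. Then $1+\tau\cL$ is a bijection of $C^\infty_\circ$.
\end{lemma}

\begin{proof}
If $\eta+\tau\cL\eta=0$, we multiply by $d^{s-1}\phi$, where $\phi=G\psi$. We get $\langle\psi,G\psi\rangle+\tau\int\rho a\nabla\phi\cdot\nabla\phi=0$, so $\eta=0$.

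Given $h\in C^\infty_\circ$, take $\phi$ as in \eqref{eq:neumann}. Since $\langle G^{-1}1,1\rangle>0$, there is a unique constant $c$ for which $\psi=G^{-1}(\phi+c)$ has mean zero. By Theorem \ref{thm:grubb}(ii) in $X(\Omega)$, $\psi$ is a large function. Thus $\mathcal Th:=\eta$ defines a right inverse of $\cL$ on $C^\infty_\circ$.

Lemma \ref{lem:poinc} gives $\|\psi\|_H\le C\|\nabla\phi\|_\rho$. Hence, by \eqref{eq:neumann} and Proposition \ref{prop:ell} with $\La=1$, we have $\|\mathcal Th\|_{C^{\beta+s}}\le C\|h\|_{C^\beta}$ for nonresonant $\beta$. Let $E_\beta$ be the closure of $C^\infty_\circ$ in $C^\beta$. Then $\mathcal T$ maps $E_\beta$ into $E_{\beta+s}$, and is compact on $E_\beta$.

If $h\in C^\infty_\circ$ and $\eta\in E_\beta$ solves $(\tau+\mathcal T)\eta=\mathcal Th$, then $\eta$ is smooth by iteration, and $\eta+\tau\cL\eta=h$. In particular $\tau+\mathcal T$ is injective on $E_\beta$. By the Fredholm alternative it is also surjective.
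\end{proof}

\section{The linearized evolution}\label{sec:lin}

We now consider
\begin{equation}\label{eq:lin}
\partial_t\zeta+a\nabla G\psi=f,\qquad\psi=d^{s-1}\eta=-\dvg(\rho\zeta).
\end{equation}

\begin{proposition}\label{prop:lin}
Let $X$ be $\La$-regular on $[0,T]\times\Ob$, with $T\le1$. For every $m$ there is $m'=m'(n,s,m)$ such that the following holds.
\begin{enumerate}
\item[(i)] If $f$ is flat, then \eqref{eq:lin} has a flat solution, independent of $m$, with
\[
\|\zeta\|_{m,\La}\le C\La^r\|f\|_{m',\La}.
\]
The constant $C$ does not depend on $T$.
\item[(ii)] Let $\zeta$ be any smooth solution and let $0<t_1<T$. Then
\[
\|\eta\|_{m,\La}+\|\partial_t\zeta\|_{m,\La}\le C(t_1)\La^r\big(\|f\|_{m',\La}+\|\eta(0)\|_\infty\big),
\]
where the norms on the left are taken over $[t_1,T]\times\Ob$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h=-d^{1-s}\dvg(\rho f)=-d\dvg f-s\nabla d\cdot f$. Equation \eqref{eq:lin} implies
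\begin{equation}\label{eq:scalar}
\partial_t\eta+\cL\eta=h.
\end{equation}
Conversely, if $f$ is flat, a flat solution of \eqref{eq:scalar} gives the flat solution $\zeta=\int_0^t(f-a\nabla G\psi)$ of \eqref{eq:lin}. By \eqref{eq:Greg}, it suffices to construct and estimate $\eta$. We write $\cN=\|f\|_{m',\La}+\|\eta(0)\|_\infty$, with $m'$ as large as needed.

\emph{Step 1: approximation.} Let $f$ be flat. We replace $\partial_t$ in \eqref{eq:scalar} by $D_\tau\eta(t)=(\eta(t)-\eta(t-\tau))/\tau$, keeping $t$ as a continuous variable. We set $\eta=0$ for $t\le0$. Lemma \ref{lem:res} determines $\eta(t)\in C^\infty_\circ$ for all $t\le T$. With $\phi=G\psi$ and $A=G^{-1}$, the equation reads
\begin{equation}\label{eq:disc}
D_\tau(A\phi)-\dvg(\rho a\nabla\phi)=-\dvg(\rho f).
\end{equation}
We put $A(t)=A(0)$ for $t<0$. The operator $A-\tau\dvg(\rho a\nabla\,\cdot):V\to V^*$ is coercive, and smooth in $t\in[0,T]$. Hence $\phi\in C^\infty((-\infty,T];V)$.

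For fixed $\tau$, each $|\eta(t)|_\beta$ is bounded in $t$. This follows from Proposition \ref{prop:ell} and \eqref{eq:mix1}, by induction over the finitely many time steps.

\emph{Step 2: time derivatives.} Let $\phi_j=\partial_t^j\phi$. Differentiating \eqref{eq:disc}, we find
\begin{equation}\label{eq:phij}
D_\tau(A\phi_j)-\dvg(\rho a\nabla\phi_j)=-\dvg(\rho F_j)-D_\tau R_j,
\end{equation}
where
\[
F_j=\partial_t^jf-\sum_{i<j}\tbinom ji(\partial_t^{j-i}a)\nabla\phi_i,\qquad
R_j=\sum_{i<j}\tbinom ji(\partial_t^{j-i}A)\phi_i.
\]
By \eqref{eq:Greg}, $\|\partial_tR_j\|_H\le C\sum_{i\le j}\La^{s(j-i)}\|\phi_i\|_*$. Let $E=\langle A\phi_j,\phi_j\rangle\asymp\|\phi_j\|_*^2$. The Cauchy--Schwarz inequality for $A(t-\tau)$ gives
\[
\langle D_\tau(A\phi_j),\phi_j\rangle\ge\tfrac12D_\tau E+\tfrac12\langle(D_\tau A)\phi_j,\phi_j\rangle\ge\tfrac12D_\tau E-CE.
\]

We pair \eqref{eq:phij} with $e^{-\gamma t}\phi_j$ and integrate over $(0,T)$. If $\gamma\tau\le1$, then
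\[
\int e^{-\gamma t}D_\tau E\ge\frac\gamma2\int e^{-\gamma t}E,\qquad
\int e^{-\gamma t}\|D_\tau R_j\|_H^2\le\int e^{-\gamma t}\|\partial_tR_j\|_H^2.
\]
Choose $\gamma$ large, depending on $j$ but not on $\La$, so as to absorb all multiples of $E$. For small $\tau$ we obtain
\[
\|\phi_j\|_{L^2(0,T;V)}\le C\|\partial_t^jf\|_\infty+C\sum_{i<j}\La^{s(j-i)}\|\phi_i\|_{L^2(0,T;V)}.
\]
By induction, $\|\phi_j\|_{L^2(0,T;V)}\le C\La^{sj}\cN$. Since $\psi=A\phi$ vanishes for $t\le0$,
\begin{equation}\label{eq:time}
\sup_t\|\partial_t^j\psi\|_H\le\|\partial_t^{j+1}\psi\|_{L^2(0,T;H)}\le C\La^{s(j+1)}\cN.
\end{equation}

\emph{Step 3: space derivatives.} Let $\beta$ be nonresonant and let $y=\sup_t|\eta|_{\beta+s}$, which is finite. We have $\cL\eta=h-D_\tau\eta$ and $|D_\tau\eta|_\beta\le\sup_t|\partial_t\eta|_\beta$. Proposition \ref{prop:ell}, \eqref{eq:mix2} and \eqref{eq:time} give
\[
y\le C\La^{-s}\sup_t|\partial_t\eta|_\beta+C\La^r\cN\le Cy^{1-1/N}(\La^r\cN)^{1/N}+C\La^r\cN.
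\]
Thus $y\le C\La^r\cN$. Using \eqref{eq:mix2} again for the mixed derivatives, we get $\|\eta\|_{m,\La}\le C\La^r\cN$ for all small $\tau$. Letting $\tau\to0$ along a diagonal subsequence proves (i).

\emph{Step 4: proof of (ii).} Now \eqref{eq:phij} holds with $\partial_t$ in place of $D_\tau$. We pair it with $t^{2j}e^{-\gamma t}\phi_j$. For $j=0$ the only new term is $E(0)\le C\|\eta(0)\|_\infty^2$. Integrating up to an arbitrary time, we also get $\sup_t\|\psi\|_H\le C\cN$.

For $j\ge1$ the new term is $j\int t^{2j-1}e^{-\gamma t}E$. The equation differentiated $j-1$ times gives
\[
E=\langle\partial_t^j\psi-R_j,\phi_j\rangle\le C\|\phi_j\|_V\Big(\|\partial_t^{j-1}f\|_\infty+\sum_{i<j}\La^{s(j-i)}\|\phi_i\|_V\Big).
\]
Young's inequality and induction now yield $\|t^j\phi_j\|_{L^2(0,T;V)}\le C\La^{sj}\cN$.

It follows that $\bar\psi=t_+^{N+1}\psi$ satisfies \eqref{eq:time} for $j\le N$. We repeat Step 3 for $\bar\eta=t_+^{N+1}\eta$, which solves
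\[
\cL\bar\eta=t^{N+1}h-\partial_t\bar\eta+(N+1)t^N\eta.
\]
By \eqref{eq:mix1} with $N+1$ in place of $N$,
\[
t^N|\eta|_\beta\le C|\bar\eta|_{\beta+s}^{N/(N+1)}(\La^r\cN)^{1/(N+1)}.
\]
So the last term is absorbed in the same way. We conclude that $\|\bar\eta\|_{m,\La}\le C\La^r\cN$ for $N$ large, which proves (ii).
\end{proof}

\section{Existence of smooth solutions}\label{sec:NM}

The time of existence in the next result depends on finitely many derivatives of the datum.

\begin{proposition}\label{prop:exist}
For every integer $m_1\ge k_0$ there is $m_2=m_2(n,s,m_1)$ with the following property. Given $C_0>0$ and $0<\delta\le\delta_0/2$, there are $T\in(0,1]$ and $C_1$ such that, for every smooth $X^0$ with
\[
\|X^0-\id\|_{C^1}\le\delta_0/2,\qquad\|X^0\|_{C^{m_2}}\le C_0,
\]
there is $X\in C^\infty([0,T]\times\Ob)$ satisfying
\[
\cF(X)=0,\qquad X(0)=X^0,\qquad\|X\|_{C^{m_1}}\le C_1,\qquad\sup_t\|X(t)-X^0\|_{C^5}\le\delta.
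\]
\end{proposition}

\begin{proof}
\emph{Step 1: an approximate solution.} Differentiating $\partial_tX=-\nabla_XP$ at $t=0$ determines smooth functions $X^j=\partial_t^jX(0)$ recursively. By Lemma \ref{lem:pot}, $\|X^j\|_{C^k}$ is bounded in terms of $\|X^0\|_{C^{k+2j}}$.

Let $\ell\ge m_1$ be an integer to be fixed below, and put $m_2=3\ell$. Sum the series $\sum t^jX^j/j!$ by Borel's method. We cut off only the terms with $j>\ell$, so that their $C^{j-1}$ norms are at most $2^{-j}$. The result is a smooth map $\bar X$ with $\|\bar X\|_{C^\ell}\le C(C_0)$. For small $T$ we have $\|\bar X(t)-X^0\|_{C^5}\le\delta/2$. Moreover $\cF(\bar X)$ is flat, and $\|\cF(\bar X)\|_\infty\le C(C_0)T$ by Lemma \ref{lem:F}.

\emph{Step 2: the iteration.} Let $X_0=\bar X$ and $\La_{k+1}=\La_k^{3/2}$. Given $X_k$, let $\zeta_k$ be the flat solution of \eqref{eq:lin} with $X=X_k$ and $f=-DX_k^{-1}\cF(X_k)$. Set
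\[
\xi_k=DX_k\zeta_k,\qquad X_{k+1}=X_k+\cS_{\La_{k+1}}\xi_k,\qquad e_k=\|\cF(X_k)\|_\infty.
\]
Since $X_k-\bar X$ is flat, so is $\cF(X_k)$. We claim that, for suitable $\nu$ and $\La_0$,
\begin{equation}\label{eq:ind}
e_k\le\La_k^{-\nu},\qquad\|\xi_k\|_\infty\le\La_{k+1}^{-m_1-1}.
\end{equation}

Assume the first inequality for $k$, and the second for all smaller indices. By \eqref{eq:St}, $\|X_k-\bar X\|_{C^{m_1}}\le C/\La_0\le\delta/2$. Also by \eqref{eq:St}, $X_k$ is $\La_k$-regular. Its constants of order $m$ are at most $C_m+\|\bar X\|_{C^{m+k_0}}$, independently of $k$ and $\La_0$. Then \eqref{eq:Greg}, \eqref{eq:interp} and Proposition \ref{prop:lin}(i) give
\begin{equation}\label{eq:xik}
\cF(X_k),\ \zeta_k,\ \xi_k=O_{\La_k}\big(\La_k^re_k^{9/10}\big).
\end{equation}
By Lemma \ref{lem:F},
\[
\cF(X_{k+1})=(\zeta_k\cdot\nabla)\cF(X_k)+\cF'(X_k)(\cS_{\La_{k+1}}\xi_k-\xi_k)+\mathcal Q,
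\]
with $\|\mathcal Q\|_\infty\le C\|\cS_{\La_{k+1}}\xi_k\|_{C^2}^2$. We estimate the middle term by \eqref{eq:St} with $m$ large. After increasing $r$, we obtain for every $L>0$
\begin{equation}\label{eq:ek}
e_{k+1}\le C\La_k^re_k^{9/5}+C_L\La_k^{-L}.
\end{equation}

Fix $\nu=10(r+m_1+1)$ and $L=2\nu$. Then $\|\xi_k\|_\infty\le C\La_k^{-4\nu/5}$, which in particular makes $X_{k+1}$ admissible. Also $e_{k+1}\le C\La_k^{-17\nu/10}$. This closes the induction if $\La_0$ is large.

These two bounds use finitely many derivatives of $\bar X$, and their number depends only on $n,s,m_1$. We take $\ell$ to be at least that number. Then $\La_0$ depends on $X^0$ only through $C_0$. Finally we choose $T$ so small that $e_0\le\La_0^{-\nu}$. This proves \eqref{eq:ind}.

\emph{Step 3: smoothness.} By \eqref{eq:ind} and \eqref{eq:ek}, $e_{k+1}\le Ce_k^{17/10}+C_L\La_k^{-L}$ for every $L$. Here $C_L$ may depend on higher norms of $\bar X$. Hence a bound $e_k=O(\La_k^{-\nu'})$ improves to $e_k=O(\La_k^{-17\nu'/15})$. So $e_k$ decays faster than every power of $\La_k$. By \eqref{eq:xik} and \eqref{eq:St}, $X_k$ converges in every $C^m$, and the limit has the required properties.
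\end{proof}

\section{Higher order regularity of the free boundary}\label{sec:smooth}

Let $\Psi$ be a diffeomorphism of $\Ob$ with $\Psi_\#\rho=\rho$. Then $X\circ\Psi$ describes the same density as $X$, and $\cF(X\circ\Psi)=\cF(X)\circ\Psi$. We call $X\circ\Psi$ a \emph{relabeling} of $X$.

\begin{proposition}\label{prop:smooth}
There are $m_1=m_1(n,s)\ge k_0$ and $\delta_2\in(0,\delta_0/2]$ with the following property. Let $X$ be a smooth solution of $\cF(X)=0$ on $[0,T]$, $T\le1$, with
\[
\|X\|_{C^{m_1}}\le C_1,\qquad\sup_t\|X(t)-\id\|_{C^5}\le\delta_2.
\]
Then, for all $k\in\N$ and $t_*\in(0,T)$, there is an admissible relabeling $X'$ with
\[
\|X'\|_{C^k([t_*,T]\times\Ob)}\le C(n,s,d,k,t_*,T,C_1).
\]
The number $\delta_2$ is uniform in the sense of Remark \ref{rem:unif}.
\end{proposition}

\begin{proof}
Let $u=X_\#\rho$. For a time $t_1$, write $u(t_1)=w_+^s$ as in Lemma \ref{lem:moser}(ii), and define the relabeling
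\begin{equation}\label{eq:relabel}
X'(t)=X(t)\circ X(t_1)^{-1}\circ X_w.
\end{equation}
We choose $\delta_2$ so that Lemma \ref{lem:moser} applies and $\|X'(t)-\id\|_{C^1}\le\delta_0/2$ for all $t$ and $t_1$. The map $X(t)\circ X(t_1)^{-1}$ is unchanged when $X$ is relabeled. So these bounds do not deteriorate when the construction is repeated.

\emph{Step 1: accuracy.} We say that $f$ has \emph{accuracy} $m$ if for every $\La\ge1$ there is $f_\La=O_\La(1)$ with $\|f-f_\La\|_\infty\le C\La^{-m}$. Here and below, constants depend only on $n,s,d,C_1$, the orders, and the times involved. By \eqref{eq:interp}, $f_{2\La}-f_\La=O_\La(\La^{1-m})$. Summing over dyadic scales, we get for $j\le m-2$
\begin{equation}\label{eq:acc}
\|f\|_{C^j}\le C,\qquad\|f-f_\La\|_{C^j}\le C\La^{j+1-m},\qquad D_{t,x}^jf_\La=O_\La(1).
\end{equation}
Extending $X$ to negative times and using \eqref{eq:St}, we see that $X$ has accuracy $\lfloor sm_1\rfloor$. We prove the following.

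\smallskip
\noindent\emph{Claim.} There is an integer $r_0=r_0(n,s)$ with the following property. Suppose that $X$, or one of its relabelings \eqref{eq:relabel}, has accuracy $m>r_0$ on $[t_0,T]$. Then, for $t_0<t_1<T$, the map \eqref{eq:relabel} has accuracy $2m-r_0$ on $[t_1,T]$.
\smallskip

Take $m_1$ with $\lfloor sm_1\rfloor>r_0$. The proposition then follows from \eqref{eq:acc} and finitely many applications of the claim, at increasing times below $t_*$. In proving the claim we denote the given map by $X$. We may assume that $\La$ is large, and that $m$ exceeds the fixed exponents that occur.

\emph{Step 2: linearization at $Y=X_\La$.} By \eqref{eq:acc}, $Y$ is $\La$-regular. Write $X-Y=\xi=DY\zeta$. Since $\cF(X)=0$, Lemma \ref{lem:F} shows that $\zeta$ solves \eqref{eq:lin}, with the coefficients of $Y$ and with $f=f_1+f_2$. Here
\[
f_1=-DY^{-1}\cF(Y),\qquad f_2=-DY^{-1}\big(\mathcal Q+(\zeta\cdot\nabla)\cF(Y)\big),
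\]
and $\mathcal Q=\cF(X)-\cF(Y)-\cF'(Y)\xi$.

We have $\|\cF(Y)\|_{C^j}\le C\|\xi\|_{C^{j+2}}$ and $\cF(Y)=O_\La(\La)$. Let $j_0$ be the order $m'$ that Proposition \ref{prop:lin} assigns to the order $2$. By \eqref{eq:acc} and \eqref{eq:interp},
\[
f_1=O_\La(\La^{r-m}),\qquad\|f_2\|_{C^{j_0}}\le C\La^{r-2m}.
\]

Let $t'=(t_0+t_1)/2$. Let $\theta(t)$ be a cutoff that vanishes near $t_0$ and equals one for $t\ge t'$. Let $\zeta_2$ be the solution with right-hand side $\theta f_2$ that is flat at $t_0$, and put $\zeta_1=\zeta-\zeta_2$. By Proposition \ref{prop:lin}(i),
\[
\|\zeta_2\|_{C^2}\le C\La^{r-2m},\qquad\|\zeta_1\|_{C^2}\le C\La^{r-m}.
\]
On $[t',T]$, the function $\zeta_1$ solves \eqref{eq:lin} with right-hand side $f_1$. Let $\eta_1=-d^{1-s}\dvg(\rho\zeta_1)$. Proposition \ref{prop:lin}(ii) gives
\begin{equation}\label{eq:eta1}
\eta_1,\ \partial_t\zeta_1=O_\La(\La^{r-m})\qquad\text{on }[t_1,T].
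\end{equation}

\emph{Step 3: removing the rough part.} Using \eqref{eq:neumann}, solve $-\dvg(\rho\nabla\chi)=d^{s-1}\eta_1(t_1)$. Put $\zeta_0=\zeta_1(t_1)-\nabla\chi$. Then $\dvg(\rho\zeta_0)=0$ and $\|\zeta_0\|_{C^2}\le C\La^{r-m}$. By \eqref{eq:eta1},
\[
\zeta_1-\zeta_0=\nabla\chi+\int_{t_1}^t\partial_t\zeta_1=O_\La(\La^{r-m}).
\]
Therefore $Z=Y+DY(\zeta_1-\zeta_0)$ is $\La$-regular on $[t_1,T]$.

The equation $d\dvg\zeta_0+s\nabla d\cdot\zeta_0=0$ shows that $\zeta_0$ is tangent to $\partial\Omega$. So the time-one flow $\Phi$ of $-\zeta_0$ preserves $\Ob$ and $\rho$. For each $t$, up to an error of size $C\|\zeta_0\|_{C^2}^2$ in $C^1(\Ob)$, the map $X\circ\Phi$ equals
\[
X-DX\zeta_0=Z+DY\zeta_2-D\xi\,\zeta_0.
\]
Hence
\begin{equation}\label{eq:double}
\sup_{t_1\le t\le T}\|X(t)\circ\Phi-Z(t)\|_{C^1}\le C\La^{r-2m}.
\end{equation}

\emph{Step 4: conclusion.} The map $\Phi$ depends on $\La$, but the density and the flow between two times do not see it. Thus \eqref{eq:double} gives, on $X(t_1,\Ob)$ and for $t\ge t_1$,
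\[
|u(t_1)^{1/s}-w_{Z(t_1)}|+|X(t)\circ X(t_1)^{-1}-Z(t)\circ Z(t_1)^{-1}|\le C\La^{r-2m}.
\]
Both approximating functions are $O_\La(1)$ on bounded subsets of $\R^n$. So $u(t_1)^{1/s}$ has accuracy $2m-r$ on $X(t_1,\Ob)$, where we take $r$ to be an integer. By \eqref{eq:acc} and Lemma \ref{lem:moser}, $X_w$ is bounded in $C^{2m-r-5}$.

It follows that $Z(t)\circ Z(t_1)^{-1}\circ S_\La X_w$ is $O_\La(1)$ and lies within $C\La^{r+5-2m}$ of $X'$. This proves the claim.
\end{proof}

\section{Uniqueness of weak solutions}\label{sec:uniq}

\begin{proposition}\label{prop:uniq}
Let $u=w_+^s$ be a weak solution of \eqref{eq:PME} on $[0,T]$ with bounded support. Assume that $w\in C^3([0,T]\times\R^n)$, that each $w(t)$ is a defining function, and that $p=Iu$ belongs to $C^3(\overline{\{u>0\}})$. Then every weak solution $\mu$ with $\mu(0)=u(0)$ equals $u$.
\end{proposition}

\begin{proof}
\emph{Step 1: the pressure outside the support.} Extend $p$ from $\overline{\{u>0\}}$ to a compactly supported function $\tilde p\in C^3([0,T]\times\R^n)$. Put
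\[
v=-\nabla\tilde p,\qquad D_t=\partial_t+v\cdot\nabla,\qquad q=p-\tilde p,\qquad\ell=\dist(x,\{u(t)>0\}).
\]
We have $\partial_tu+\dvg(uv)=0$. Hence $p$ and $D_tp$ both have the form $\int k(x,y)u(y)\,dy$, with
\[
k=g(x-y)\qquad\text{and}\qquad k=\nabla g(x-y)\cdot(v(x)-v(y)),
\]
respectively. In both cases, on bounded sets,
\[
|k|+|(\nabla_x+\nabla_y)k|+|x-y|^2|D_x^2k|\le Cg(x-y).
\]

Since $|\nabla u|\le Cw^{s-1}$ in $\{w>0\}$, an integration by parts and \eqref{eq:int} show that $p$, $D_tp$ and their spatial gradients are continuous. Since $u(y)\le C|x-y|^s$ whenever $u(x)=0$, their Hessians are $O(\ell^{-s})$ for $0<\ell\le1$. Both $q$ and $D_tq$ vanish on the support, together with their gradients. Therefore $|D_tq|\le C\ell^{2-s}$ for $\ell\le1$.

Let $x_0\in\partial\{u(t)>0\}$ have outer normal $e$. By scaling and dominated convergence, uniformly in $(t,x_0)$,
\[
\ell^s\partial_{ee}p(x_0+\ell e)\to|\nabla w(x_0)|^s\int\partial_{ee}g(e-y)\,(-e\cdot y)_+^s\,dy\qquad\text{as }\ell\to0.
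\]
Second derivatives of $g$ in directions orthogonal to $e$ integrate to zero on the hyperplanes $\{e\cdot y=\mathrm{const}\}$. So we may replace $\partial_{ee}g$ by $\Delta g=K$, and the limit is positive. Hence $q\ge c\ell^{2-s}$ for small $\ell$.

Let $0\le\chi\le1$ be a smooth cutoff that equals one near $\overline{\{u>0\}}$ and is supported where $\ell$ is that small. Replace $\tilde p$ by $\chi\tilde p+(1-\chi)(p-1)$, so that $q$ becomes $\chi q+1-\chi$. Now $v$ is bounded and Lipschitz in $x$, the function $q-1$ is $C^1$ with compact support, and
\begin{equation}\label{eq:q}
q\ge0,\qquad|D_tq|\le Cq,\qquad q=0\ \text{ on }\{u>0\}.
\end{equation}

\emph{Step 2: the modulated energy.} Let $f=\mu-u$, $\phi=If$, and
\[
\mathcal H=\tfrac12\|f\|_H^2+\int q\mu.
\]
We have $\partial_tf=\dvg(\mu\nabla(\phi+q)-fv)$. The flux and $\nabla\phi$ both lie in $L^2((0,T)\times\R^n)$, so we may test with $\phi$ after truncating in frequency. We may also test the equation for $\mu$ with $q$, since its flux is integrable. Adding the two identities gives
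\[
\frac{d}{dt}\mathcal H=-\int\mu|\nabla(\phi+q)|^2+\int fv\cdot\nabla\phi+\int\mu D_tq.
\]
By mollifying $g$ and symmetrizing, for a.e.\ $t$,
\[
2\int fv\cdot\nabla\phi=\iint\nabla g(x-y)\cdot(v(x)-v(y))f(x)f(y)
=\frac{d}{d\eps}\Big|_{\eps=0}\|(\id+\eps v)_\#f\|_H^2.
\]
By \eqref{eq:push}, this is at most $C\|f\|_H^2$. Together with \eqref{eq:q} we obtain $\mathcal H'\le C\mathcal H$. Since $\mathcal H(0)=0$, we conclude that $\mu=u$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Take $m_1$ from Proposition \ref{prop:smooth} and $m_2$ from Proposition \ref{prop:exist}, and set $m_0=m_2+3$. Note that $m_0\ge10$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The construction works for both values of $\kappa$. Mollify $w_0$ and multiply by constants. This gives smooth defining functions $w^i\to w_0$ in $C^{m_0}$ with $\int(w^i)_+^s=\int u_0$. We fix $d=w^{i_0}$ with $i_0$ large. By Lemma \ref{lem:moser} and Remark \ref{rem:unif}, for $i\ge i_0$ the maps $X_{w^i}$ are bounded in $C^{m_2}$ and satisfy $\|X_{w^i}-\id\|_{C^5}\le\delta_2/2$.

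Proposition \ref{prop:exist}, with $\delta=\delta_2/2$, gives smooth solutions with these data on a common interval $[0,T]$. They are bounded in $C^{m_1}$. By Lemma \ref{lem:pot}, their pressures $P$ are bounded in $C^{m_1-1}$. A subsequence converges to a solution $X\in C^{m_1-1}$ of $\cF(X)=0$. The density $u=X_\#\rho$ solves \eqref{eq:kappa} with datum $u_0$.

The function $\nabla Iu$ is bounded by \eqref{eq:int} and decays like $|x|^{1-n-2s}$. Thus, for $\kappa=0$, $u$ is a weak solution. It is the only one by Proposition \ref{prop:uniq}.

Fix $k$ and $t_*>0$. By Proposition \ref{prop:smooth}, the approximations have admissible relabelings that are bounded in $C^{k+2}([t_*,T]\times\Ob)$. In the limit, $u=X'_\#\rho$ for an admissible $X'\in C^{k+1}$. So $u=(w_{X'})_+^s$ for $t\ge t_*$, where $w_{X'}$ is $C^k$ in $(t,x)$ and is a defining function for each $t$. Since $k$ and $t_*$ are arbitrary, the theorem follows.
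\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We take $\kappa=1$ and $d=d_*$. We write $U$ for the solution of \eqref{eq:kappa}, and until the last lines $t$ denotes the rescaled time.

\emph{Step 1: global existence.} The energy $\mathcal E(U)=\frac12\|U\|_H^2+\frac12\int|x|^2U$ is nonincreasing, since its derivative is $-\int\rho|\partial_tX|^2$. The function $P_*=IU_*+|x|^2/2$ is radial and $C^1$. It is harmonic in $B_1$ and subharmonic outside. So it is constant in $B_1$ and not smaller outside. For $U$ with the mass of $U_*$, it follows that
\begin{equation}\label{eq:gap}
\mathcal E(U)-\mathcal E(U_*)=\tfrac12\|U-U_*\|_H^2+\int(P_*-P_*(0))U\ge\tfrac12\|U-U_*\|_H^2.
\end{equation}

Let $\mathcal U$ be the set of densities $w_+^s$ of this mass with $\|w-d\|_{C^{m_0}}\le\delta$. For a small fixed $\delta$, the preceding proof applies to all data in $\mathcal U$, with the same $d$ and $T$. By Proposition \ref{prop:smooth} and Lemma \ref{lem:moser}(ii), for $t\in[T/2,T]$ we have $U(t)=w_+^s$. Here $w$ is $C^4$-close to $d$ and ranges in a fixed bounded subset of $C^\infty$.

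Suppose that a sequence of such densities converges to $U_*$ in $\|\cdot\|_H$. Every $C^\infty$ limit of the functions $w$ then equals $d$ on $\overline{B_1}$ and has the same positivity set. Hence $\|U^{1/s}-d\|_{C^k(\overline{\{U>0\}})}\to0$ for all $k$. By Lemma \ref{lem:moser}(ii), the functions $w$ may be chosen so that $w\to d$ in $C^k(\R^n)$.

Now $\mathcal E(u_0)\to\mathcal E(U_*)$ as $\eps\to0$. So \eqref{eq:gap} shows that $U(T)\in\mathcal U$ when $\eps$ is small. Since the energy does not increase, the argument can be repeated indefinitely. The solution is therefore global. It is unique by Proposition \ref{prop:uniq} in the original variables, and restarting at intermediate times shows that it is smooth for all $t>0$. For $t\ge T/2$, the maps $X_{w(t)}$ are bounded in every $C^k$. They are as close to the identity in $C^{k_0+2}$ as we wish, if $\eps$ is small.

\emph{Step 2: decay of the velocity.} Fix $t_1\ge T$, and label the particles so that $X(t_1)=X_{w(t_1)}$. Since $\cF(\id)=0$, the norm $\|\partial_tX(t_1)\|_{C^{k_0}}$ is small. By Lemma \ref{lem:pot}, so is $\|\partial_tG(t_1)\|_{H\to H^*}$.

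Differentiate $\cF(X)=0$ in time and use \eqref{eq:good}. We find that $\zeta=DX^{-1}\partial_tX=-a\nabla P$ solves \eqref{eq:lin} with $f=0$. The corresponding $\psi$ has mean zero, and $X_\#\psi=\partial_tU$. Hence $y=\|\partial_tU\|_H^2=\langle\psi,G\psi\rangle$ satisfies, at $t=t_1$,
\[
y'=\langle\psi,(\partial_tG)\psi\rangle-2\int\rho a\nabla G\psi\cdot\nabla G\psi\le-cy.
\]
Here we used Lemma \ref{lem:poinc} in the form $y\le C\|\psi\|_H\|\nabla G\psi\|_\rho$. Thus $y$ decays exponentially. In the same way,
\[
\int\rho a\nabla P\cdot\nabla P=-\langle\psi,P\rangle\le Cy^{1/2}\|\nabla P\|_\rho,
\]
so the velocity decays exponentially in $L^2(U)$. By interpolation with the uniform bounds, it is at most $C_ke^{-ct}$ in $C^k(\overline{\{U>0\}})$, with $c$ independent of $k$. Consequently the flow converges to a diffeomorphism, at this rate, in every $C^k$.

\emph{Step 3: the limit.} The limiting density $U_\infty$ has a smooth defining function that is $C^4$-close to $d$, and $IU_\infty+|x|^2/2$ is constant on its support. For $i\ne j$, the function $(x_i\partial_j-x_j\partial_i)U_\infty$ is a large function whose potential vanishes on that support. Its $H$ norm is therefore zero.

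Thus $U_\infty$ is radial, its support is a ball, and $(-\Delta)^sU_\infty=n$ there. Since the mass is conserved, $U_\infty=U_*$. Step 2 now gives
\[
\|U^{1/s}-d_*\|_{C^k(\overline{\{U>0\}})}\le C_ke^{-ct}
\]
for $t$ bounded away from zero. In the original time variable, $e^{-ct}$ becomes $R(t)^{-c}$.
\end{proof}

\begin{thebibliography}{CHSV15}
\bibitem[Aba15]{Aba15} N. Abatangelo, \emph{Large $s$-harmonic functions and boundary blow-up solutions for the fractional Laplacian}, Discrete Contin. Dyn. Syst. 35 (2015).
\bibitem[AbRo20]{AbRo20} N. Abatangelo, X. Ros-Oton, \emph{Obstacle problems for integro-differential operators: higher regularity of free boundaries}, Adv. Math. 360 (2020).
\bibitem[Ali89]{Ali89} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
\bibitem[BRW25]{BRW25} B. Barrios, X. Ros-Oton, M. Weidner, \emph{Higher regularity in nonlocal free boundary problems}, preprint (2025).
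\bibitem[BIK15]{BIK15} P. Biler, C. Imbert, G. Karch, \emph{The nonlocal porous medium equation: Barenblatt profiles and other weak solutions}, Arch. Ration. Mech. Anal. 215 (2015).
\bibitem[BKM10]{BKM10} P. Biler, G. Karch, R. Monneau, \emph{Nonlinear diffusion of dislocation density and self-similar solutions}, Comm. Math. Phys. 294 (2010).
\bibitem[Bon81]{Bon81} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).
\bibitem[CSV13]{CSV13} L. Caffarelli, F. Soria, J. L. V\'azquez, \emph{Regularity of solutions of the fractional porous medium flow}, J. Eur. Math. Soc. 15 (2013).
\bibitem[CaVa11a]{CaVa11a} L. Caffarelli, J. L. V\'azquez, \emph{Nonlinear porous medium flow with fractional potential pressure}, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem[CaVa11b]{CaVa11b} L. Caffarelli, J. L. V\'azquez, \emph{Asymptotic behaviour of a porous medium equation with fractional diffusion}, Discrete Contin. Dyn. Syst. 29 (2011).
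\bibitem[CaVa16]{CaVa16} L. Caffarelli, J. L. V\'azquez, \emph{Regularity of solutions of the fractional porous medium flow with exponent $1/2$}, St. Petersburg Math. J. 27 (2016).
\bibitem[CHSV15]{CHSV15} J. A. Carrillo, Y. Huang, M. C. Santos, J. L. V\'azquez, \emph{Exponential convergence towards stationary states for the 1D porous medium equation with fractional pressure}, J. Differential Equations 258 (2015).
\bibitem[ChJe21]{ChJe21} Y.-P. Choi, I.-J. Jeong, \emph{Classical solutions for fractional porous medium flow}, Nonlinear Anal. 210 (2021).
\bibitem[CoSh12]{CoSh12} D. Coutand, S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem[DaHa98]{DaHa98} P. Daskalopoulos, R. Hamilton, \emph{Regularity of the free boundary for the porous medium equation}, J. Amer. Math. Soc. 11 (1998).
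\bibitem[Due16]{Due16} M. Duerinckx, \emph{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. 48 (2016).
\bibitem[Gru14]{Gru14} G. Grubb, \emph{Local and nonlocal boundary conditions for $\mu$-transmission and fractional elliptic pseudodifferential operators}, Anal. PDE 7 (2014).
\bibitem[Gru15]{Gru15} G. Grubb, \emph{Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators}, Adv. Math. 268 (2015).
\bibitem[Koc99]{Koc99} H. Koch, \emph{Non-Euclidean singular integrals and the porous medium equation}, Habilitation thesis, Heidelberg (1999).
\bibitem[Lin05]{Lin05} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005).
\bibitem[Mos61]{Mos61} J. Moser, \emph{A new technique for the construction of solutions of nonlinear differential equations}, Proc. Natl. Acad. Sci. USA 47 (1961).
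\bibitem[Mos65]{Mos65} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).
\bibitem[PeSe17]{PeSe17} M. Petrache, S. Serfaty, \emph{Next order asymptotics and renormalized energy for Riesz interactions}, J. Inst. Math. Jussieu 16 (2017).
\bibitem[RoWe24]{RoWe24} X. Ros-Oton, M. Weidner, \emph{Regularity for nonlocal equations with local Neumann boundary conditions}, arXiv preprint (2024).
\bibitem[Ryc99]{Ryc99} V. S. Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. 60 (1999).
\bibitem[Ser20]{Ser20} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, Duke Math. J. 169 (2020).
\bibitem[Ste70]{Ste70} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press (1970).
\bibitem[TTV24]{TTV24} S. Terracini, G. Tortone, S. Vita, \emph{Higher order boundary Harnack principle via degenerate equations}, Arch. Ration. Mech. Anal. 248 (2024).
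\bibitem[Vaz12]{Vaz12} J. L. V\'azquez, \emph{Nonlinear diffusion with fractional Laplacian operators}, Abel Symp. 7, Springer (2012).
\bibitem[Vaz14]{Vaz14} J. L. V\'azquez, \emph{Recent progress in the theory of nonlinear diffusion with fractional Laplacian operators}, Discrete Contin. Dyn. Syst. Ser. S 7 (2014).
\end{thebibliography}
\end{document}
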